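\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AF}{\mathbb{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\cond}{\mathfrak{f}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Pic}{\mathrm{Pic}}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{introth}{Theorem}
\renewcommand{\theintroth}{\Alph{introth}}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Unirationality in small characteristic]{Unirationality of certain moduli spaces of pointed curves in small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

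\begin{abstract}
In characteristic zero, the moduli space $M_{g,n}$ of $n$-pointed curves of a fixed genus $g\geq 1$ is unirational for only finitely many $n$. We show that $M_{3,n}$, $M_{4,n}$ and $M_{5,n}$ are unirational for every $n$ in characteristic $2$, and that $M_{2,n}$ and $M_{3,n}$ are unirational for every $n$ in characteristic $3$. We also show that the fiber powers of the universal principally polarized abelian surface are all unirational exactly in characteristics $2$, $3$ and $5$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M_{g,n}$ be the coarse moduli space of smooth curves of genus $g$ with $n$ ordered points. It is unirational when the general curve, together with $n$ general points on it, can be written down in terms of free parameters. To decide when this is possible is a classical problem, going back to Severi for $n=0$. Here we fix $g$ and let $n$ grow.

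\subsection{} In characteristic zero the qualitative answer is known.

\subsubsection{} For small $g$, one proves unirationality by moving the curve in a linear system or by liaison. Each marked point uses up parameters, so these constructions stop at some bound on $n$. A table of such bounds is given in \cite{KT}.

\subsubsection{} Some bound is necessary for every $g\geq 1$. The space $M_{1,n}$ is not uniruled for $n\geq 11$ \cite{BF}. For $g\geq 2$ and $n$ large, $M_{g,n}$ dominates a positive-dimensional variety of general type \cite{CHM}, and it is itself of general type if $g\geq 4$ \cite{Lo}.

\subsection{} In characteristic $p>0$ a variety of general type can be unirational, and much less is known.

\subsubsection{}\label{intro-sawin} Using a cohomological obstruction that goes back to Ekedahl, Sawin \cite{Sa} proved that $M_{1,n}$ is not uniruled if $n\geq p\geq 11$. He asked whether, for some $p$, it is uniruled or even unirational for infinitely many $n$. He also asked whether $M_g$ can be uniruled for infinitely many $g$.

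\subsubsection{} Concei\c{c}\~ao, Ulmer and Voloch \cite{CUV} found non-isotrivial curves of fixed genus over a rational function field with arbitrarily many rational points. These give rational curves on $M_{g,n}$ for all $n$, lying over special loci of $M_g$.

\subsection{} The space $M_{1,n+1}$ is birational to the $n$-th fiber power of the universal elliptic curve. So the first question in (\ref{intro-sawin}) extends to higher genus in two ways. Let $Y_n$ be the coarse moduli space of principally polarized abelian surfaces with $n$ points.

\subsubsection{}\label{prob-curves} For a given $g\geq 2$, is there a characteristic in which $M_{g,n}$ is unirational for every $n$?

\subsubsection{}\label{prob-surfaces} In which characteristics is $Y_n$ unirational for every $n$?

\medskip
Our main result answers (\ref{prob-curves}) positively for $2\leq g\leq 5$. It is proved as Theorem \ref{thm-curves}.

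\begin{introth}
Suppose that $p=2$ and $g\in\{3,4,5\}$, or that $p=3$ and $g\in\{2,3\}$. Then $M_{g,n}$ is unirational over $\FF_p$ for every $n\geq 0$.
\end{introth}

In these cases the general curve has no automorphism of order $p$, so it is not an Artin--Schreier cover of any curve. We use instead that a cover of $\PP^1$ of degree $4$ in characteristic $2$, or of degree $3$ in characteristic $3$, is generically a torsor under a twisted elementary abelian $p$-group. If one of its fibers contains no unramified point, we move this torsor along an affine line without changing the genus. Marking points then amounts to replacing the line by a torsor under a smooth connected unipotent group, and over a perfect field this is again a line.

The second result answers (\ref{prob-surfaces}). It is proved as Theorem \ref{thm-surfaces}. The main case is $p=5$, which needs a different construction.

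\begin{introth}
If $p\leq 5$, then $Y_n$ is unirational over $\FF_p$ for every $n$. If $p\geq 7$ and $n$ is large, then neither $Y_n$ nor $M_{2,n}$ is unirational over $\overline{\FF}_p$.
\end{introth}

The two theorems imply congruences for point counts and for Hecke eigenvalues of Siegel modular forms (Corollary \ref{cor-congruences}). We do not know whether $M_{2,n}$ is unirational for all $n$ when $p=5$, and we prove nothing for $g\geq 6$.

Several ingredients come from earlier work. The passage from a quartic cover to a double cover of its cubic resolvent is Recillas' construction \cite{Re}. That wild covers move in additive families with fixed branch locus is familiar from Harbater \cite{Ha} and Pries \cite{Pr}. For $p=5$ we find points of a Jacobian in an Artin--Schreier extension by dominating a surface by a product of curves, as Pries and Ulmer do in \cite{PU}. The negative half of Theorem B is an application of Sawin's method.

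\section{Artin--Schreier torsors and cohomological obstructions}

Throughout, $K$ is a perfect field of characteristic $p$, $F=K(x)$, and $\wp(z)=z^p-z$. Curves are smooth, projective and geometrically connected unless we say otherwise. Moduli spaces are taken over $\FF_p$.

\subsection{}\label{setting} Let $R/F$ be a separable field extension of degree $m$. Let $N$ be either $R$ itself or, when $p\nmid m$, the subspace of elements of trace zero. We view $N$ as a vector group over $F$. Since $\Tr(z^p)=\Tr(z)^p$, the map $\wp$ is an endomorphism of $N$.

The $m$ embeddings of $R$ identify $R\otimes_FF^\sep$ with $(F^\sep)^m$, on which $\wp$ acts coordinatewise. So $\wp:N\rightarrow N$ is an \'etale isogeny. The geometric points of its kernel $G$ form $\FF_p^m$ in the first case, and the subspace of vectors with sum zero in the second. For $\rho\in N$ we have a $G$-torsor
$$X_\rho:=\wp^{-1}(\rho),$$
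and every $G$-torsor over $F$ has this form, because $\mathrm{H}^1(F,N)=0$.

By a \emph{linear form on $G$} we mean a homomorphism $\lambda:G(F^\sep)\rightarrow\FF_p$. It extends linearly to $N\otimes_FF^\sep=G(F^\sep)\otimes_{\FF_p}F^\sep$, and the extension commutes with $\wp$.

\subsection{}\label{small-degree} Suppose now that $(p,d)$ is $(2,4)$ or $(3,3)$, and put $m=d-1$. The subspace $G_0\subseteq\FF_p^m$ of vectors with sum zero has $d$ elements. One checks directly that $S_m=\mathrm{GL}(G_0)$, that $S_d=G_0\rtimes S_m$ is the affine group of $G_0$, and that
\begin{equation}\label{coordinates}
\text{the nonzero linear forms on $G_0$ are exactly the $m$ coordinates.}
\end{equation}

\begin{definition}
A morphism $x:C\rightarrow\PP^1_K$ of degree $d$ from a curve is \emph{special} if
\begin{enumerate}
\item it is separable, and its geometric monodromy group contains $A_4$ (for $d=4$) or equals $S_3$ (for $d=3$);
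\item it is ramified at every point of some geometric fiber.
\end{enumerate}
\end{definition}

\subsection{}\label{resolvent} Let $x$ be special. The composite $\mathrm{Gal}(F^\sep/F)\rightarrow S_d\rightarrow S_m$ defines an \'etale $F$-algebra $R$ of degree $m$. By condition (1), it is the function field of a curve $\pi:T\rightarrow\PP^1$, the resolvent. Take for $N$ the elements of trace zero in $R$. The translations in $S_d$ make $\mathrm{Spec}\,K(C)$ a torsor under $G$, so
$$\mathrm{Spec}\,K(C)=X_\rho\quad\text{for some }\rho\in N.$$

Let $\Omega\supseteq K$ be algebraically closed and $r\in\Omega(T)$. Recall the Artin--Schreier conductor $\cond(r)=\sum f_P\,P$. If $\widehat{R}_P$ is the completion of $\Omega(T)$ at $P$, then $f_P=0$ when $r\in\wp(\widehat{R}_P)$. Otherwise $f_P-1$ is the least order of pole of an element of $r+\wp(\widehat{R}_P)$. Thus each $f_P$ is $0$ or at least $2$, and $\cond(r+r')\leq\max(\cond(r),\cond(r'))$. The conductor does not change when $\Omega$ is enlarged.

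\begin{lemma}\label{lem-genus}
Let $r\in\Omega(T)$ have trace zero, and suppose that $X_r$ is the generic point of a curve $C_r$ over $\Omega$.
\begin{enumerate}
\item We have $2g(C_r)=2g(T)-2+\deg\cond(r)$.
\item If $\cond(r)=0$, every fiber of $C_r\rightarrow\PP^1$ contains an unramified point.
\end{enumerate}
\end{lemma}

\begin{proof}
Under translation by $G$, the space of complex functions on the geometric points of $X_r$ splits into $d$ lines, indexed by the linear forms on $G$. By (\ref{coordinates}), the Galois group of $\Omega(x)$ permutes the $m$ nontrivial lines as it permutes the embeddings of $\Omega(T)$. The stabilizer of one of them is the Galois group of $\Omega(T)$, and it acts on that line by a character cutting out the extension $z^p-z=r$. So the permutation representation of $X_r$ is the sum of the trivial representation and the one induced from this character. Comparing Artin conductors \cite[Chapter VI]{Se} and using the Hurwitz formula, we get
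$$2g(C_r)-2+2d=(2g(T)-2+2m)+\deg\cond(r).$$
As $d=m+1$, this is (1).

For (2), let $\widehat{F}$ be the completion of $\Omega(x)$ at a point. By assumption $r=\wp(z)$ with $z\in R\otimes_F\widehat{F}$. Then $\wp(\Tr z)=0$, so $\Tr z\in\FF_p$. Hence $z-m^{-1}\Tr z$ is an $\widehat{F}$-point of $X_r$, which gives an unramified point of the fiber.
\end{proof}

We also collect the known results used for the negative half of Theorem B and for the congruences. By an \emph{eigenform} we mean a cuspidal Siegel eigenform $f$ of degree two, level one and weight $\mathrm{Sym}^j\otimes\det^k$, $k\geq 3$, which is not a Saito--Kurokawa lift. Its eigenvalue for $T(p)$ is denoted by $a_f(p)$. Cohomology is taken over $\overline{\FF}_p$ with coefficients in $\overline{\QQ}_\ell$, and divisibility is meant in the algebraic integers.

\begin{theorem}\label{thm-known}
\leavevmode
\begin{enumerate}
\item Let $V$ be an $\FF_p$-variety which is the coarse space of a smooth separated Deligne--Mumford stack. If $V$ is unirational over $\overline{\FF}_p$, then $p$ divides every Frobenius eigenvalue on $\mathrm{H}^i(V)$ for $i>0$.
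\item If $f$ is an eigenform and $n\geq j+2k-6$, then $a_f(p)$ is a sum of four Frobenius eigenvalues on $\mathrm{H}^{j+2k-3}(Y_n)$.
\item If $p\geq 7$, there is an eigenform $f$ with $p\nmid a_f(p)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \cite[Corollary 1.5]{Sa}, the eigenvalues on $\mathrm{H}^i_c(V)$ divide $p^{\dim V-1}$ for $i<2\dim V$. Poincar\'e duality gives (1).

The four-dimensional Galois representation of $f$ occurs in $\mathrm{H}^3(\mathcal{A}_2,\mathbb{V}_{j+k-3,k-3})$ by \cite{We} and \cite[Theorem 2.1]{Pe}. One passes to characteristic $p$ with the compactifications of \cite[Chapter VI]{FC}. This local system is a summand of the $(j+2k-6)$-th tensor power of the relative $\mathrm{H}^1$, and the Leray spectral sequence of an abelian scheme degenerates. This gives (2).

For $p=7$, the eigenform with $(j,k)=(6,8)$ has $a_f(7)=-107822000$ \cite{FG}, which is prime to $7$. For $p\geq 11$ there is an elliptic cuspidal eigenform of level one, of some weight $w$, whose eigenvalue $a$ at $p$ is a unit at some prime above $p$ \cite[\S3]{Sa}. Its symmetric cube is an eigenform $f$ \cite{RS}, with $a_f(p)=a^3-2p^{w-1}a$. This gives (3).
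\end{proof}

\subsection{}\label{conventions} We end this section with two conventions.

\subsubsection{}\label{perf-rational} We write $L^\perf$ for the perfect closure of a field $L$. An extension $L/K$ is \emph{perfectly rational} if $L^\perf$ is $K$-isomorphic to $K(s_1,\dots,s_r)^\perf$ for indeterminates $s_i$. Suppose that $K$ is perfectly rational over $\FF_p$ and $L$ is perfectly rational over $K$. Then an $\FF_p$-variety with an $L$-point lying over its generic point is unirational over $\FF_p$. Indeed, its function field is finitely generated, so it embeds in a field of the form $\FF_p(s_1^{1/p^e},\dots,s_r^{1/p^e})$.

\subsubsection{} A curve of genus $g$ over a field has \emph{generic moduli} if it maps to the generic point of $M_g$.

\section{Unirationality of fiber powers}

\subsection{}\label{def-Z} In the setting of \S\ref{setting}, fix $\rho,u\in N$. Let $t,x_1,\dots,x_n$ be indeterminates and $F_n=K(x_1,\dots,x_n)$. Write $N_i,G_i,\rho_i,u_i$ for the pullbacks of $N,G,\rho,u$ along $F\rightarrow F_n$, $x\mapsto x_i$. We define an $F_n$-scheme
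$$Z_n:=\Big\{(t,z_1,\dots,z_n)\in\AF^1\times\prod_iN_i\ :\ \wp(z_i)=\rho_i+tu_i\text{ for all }i\Big\}.$$
It is finite \'etale over the $t$-line. Its ring of rational functions $E_n$ is that of the $n$-th power of $X_{\rho+tu}$ over $K(t)$.

\begin{proposition}\label{prop-line}
Assume that $\lambda(u)$ is transcendental over $K$ for every nonzero linear form $\lambda$ on $G$. Then $Z_n$ becomes isomorphic to $\AF^1$ over $F_n^\perf$. In particular, $E_n$ is a field, and it is perfectly rational over $K$.
\end{proposition}

\begin{proof}
Let $H$ be the group scheme defined by the same equations with $\rho=0$, so that $Z_n$ is an $H$-torsor. The projection $t:H\rightarrow\mathbb{G}_a$ is an \'etale isogeny with kernel $\prod_iG_i$. Hence $H$ is smooth and unipotent of dimension one.

We claim that $H$ is geometrically connected. Over $\overline{F}_n$ it is a torsor over the $t$-line under an elementary abelian $p$-group. If it were disconnected, its pushout along some nonzero linear form $(\lambda_1,\dots,\lambda_n)$ would be trivial. This pushout is the cover
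$$s^p-s=t\sum_i\lambda_i(u_i),$$
which is trivial only if the sum vanishes. But for $\lambda_i\neq 0$ the element $\lambda_i(u_i)$ is algebraic over $K(x_i)$ and transcendental over $K$. These elements are therefore algebraically independent, and their sum is not zero.

Over a perfect field, a smooth connected unipotent group of dimension one is $\mathbb{G}_a$, and its torsors are trivial. So $Z_n\cong\AF^1$ over $F_n^\perf$, and $E_n^\perf=K(x_1,\dots,x_n,s)^\perf$ for a coordinate $s$ on this line.
\end{proof}

In general the genus of $X_{\rho+tu}$ is larger than that of $X_\rho$. For special covers, $u$ can be chosen so that this does not happen.

\begin{lemma}\label{lem-direction}
Let $x:C\rightarrow\PP^1_K$ be special, with $T$, $N$ and $\rho$ as in \S\ref{resolvent}. There is a nonconstant function $u\in N$ such that $\cond(\rho+tu)\leq\cond(\rho)$ for every element $t$ of every algebraically closed field $\Omega\supseteq K$.
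\end{lemma}

\begin{proof}
Let $S$ be the support of $\cond(\rho)$. It is a reduced divisor on $T$, defined over $K$, and it is nonempty by Lemma \ref{lem-genus} (2). Let $\NN\subseteq\NN'$ be the subsheaves of sections of trace zero in $\pi_*\OO_T\subseteq\pi_*\OO_T(S)$.

\textbf{Step 1:} $\NN\neq\NN'$. We may check this over $\overline{K}$, after completing at a point $a\in\pi(S)$. Let $\widehat{F}$ be the completion of $\overline{K}(x)$ at $a$, with uniformizer $\varpi$. It suffices to find $h\in\prod_{\pi(Q)=a}\widehat{R}_Q$ which is not regular, has only simple poles lying in $S$, and has regular trace. For then $h-m^{-1}\Tr h$ is a section of $\NN'$ but not of $\NN$.

Suppose that $\pi$ is ramified at some $P\in S$ above $a$. Take for $h$ the inverse of a uniformizer at $P$, and zero at the other points. It lies in the inverse different, so its trace is regular.

Suppose instead that $\pi$ is unramified at all points of $S$ above $a$. If there were only one such point $P$, the relation $\Tr\rho=0$ would give
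$$\rho_P=-\sum_{Q\neq P}\Tr(\rho_Q)\in\wp(\widehat{F}),$$
contrary to $P\in S$. So there are at least two. Take $h=\varpi^{-1}$ at one of them, $h=-\varpi^{-1}$ at another, and zero elsewhere.

\textbf{Step 2:} construction of $u$. Viewing $N$ as a constant sheaf on $\PP^1_K$, we have an exact sequence
$$N\longrightarrow\mathrm{H}^0(\PP^1,N/\NN)\longrightarrow\mathrm{H}^1(\PP^1,\NN).$$
The middle term consists of principal parts on $T$, and it is stable under $p$-th powers. By Step 1, the torsion sheaf $\NN'/\NN$ has a nonzero global section $\kappa$. The principal parts $\kappa,\kappa^p,\kappa^{p^2},\dots$ have different orders, so they are linearly independent over $K$. As $\mathrm{H}^1(\PP^1,\NN)$ has finite dimension, some $u\in N$ has a nonzero principal part of the form $\sum_jc_j\kappa^{p^j}$ with $c_j\in K$. In particular $u$ is not constant.

At each point of $T_\Omega$, modulo regular functions and the image of $\wp$, we have
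$$tu\equiv\Big(\sum_j(tc_j)^{1/p^j}\Big)\kappa .$$
So $\cond(tu)\leq 2S\leq\cond(\rho)$, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm-pencil}
Let $C/K$ be a curve of genus $g\geq 2$ with a special morphism to $\PP^1_K$. There is a curve $C_t$ over $K(t)^\perf$ with the following properties.
\begin{enumerate}
\item For every $n$, the function field of $C_t^n$ is perfectly rational over $K$.
\item The genus of $C_t$ is $g$, and its image in $M_g$ specializes to that of $C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $u$ as in Lemma \ref{lem-direction}. By (\ref{coordinates}), each $\lambda(u)$ with $\lambda\neq 0$ is a conjugate of $u$, so Proposition \ref{prop-line} applies. The field $E_1$ is separable over $K(t,x)$, and $K(t)$ is separably closed in it because $E_2$ is a field. So $E_1$ defines a curve $C_t$ over $K(t)^\perf$. The function field of $C_t^n$ has the same perfect closure as $E_n$, which proves (1).

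By Lemma \ref{lem-genus} (1) and Lemma \ref{lem-direction}, we have $g(C_t)\leq g$. Let $U\subseteq\PP^1$ be a dense open subset over which $\pi$ is \'etale and $\rho,u$ are regular. The equation $\wp(z)=\rho+tu$ defines a finite \'etale cover of $U\times\AF^1$. This is a smooth family over the $t$-line, and its fiber at $t=0$ is dense in $C$.

Extend the local ring at $t=0$ to a discrete valuation ring over which $C_t$ has a regular semistable model. The fiber at $t=0$ of the above family gives a divisorial valuation whose residue field has genus $g$. A divisorial valuation centered at a closed point of a regular surface has a residue field of genus zero. So $C$ is geometrically the normalization of a component of the semistable special fiber. Hence $g(C_t)=g$, and the stable reduction of $C_t$ is $C$. This proves (2).
\end{proof}

\begin{corollary}\label{cor-criterion}
Suppose in addition that $K$ is perfectly rational over $\FF_p$ and that $C$ has generic moduli. Then $M_{g,n}$ is unirational over $\FF_p$ for every $n$.
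\end{corollary}

\begin{proof}
By (2), $C_t$ has generic moduli. So $C_t$, marked by the generic point of $C_t^n$, maps to the generic point of $M_{g,n}$. Now use (1) and (\ref{perf-rational}).
\end{proof}

\section{A variation: families of abelian surfaces}

\subsection{} On an abelian variety one can add the conjugates of a point, so it is no longer necessary that $R/F$ have small degree. Let $u$ be an indeterminate and $\Omega$ an algebraic closure of $K(u)$. Let $\Omega(s)/\Omega(t)$ be the extension $s^p-s=tu$, with Galois group $\Gamma=\FF_p$.

\begin{proposition}\label{prop-abelian}
Let $A$ be a geometrically simple abelian surface over $K(t)$, and assume that $\Gamma$ acts nontrivially on $A(\Omega(s))\otimes\QQ$. Then for every $n$, the function field of $A^n$ embeds over $K$ in a perfectly rational extension of $K$.
\end{proposition}

\begin{proof}
Choose $\sigma\in A(\Omega(s))$ such that $\delta:=\sigma(s+1)-\sigma(s)$ has infinite order.

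\textbf{Step 1:} $\delta$ is not algebraic over $K(t)$. The fields $\Omega$ and $\overline{K(t)}$ are linearly disjoint over $\overline{K}$. So there is an automorphism $\iota$ of $\overline{\Omega(t)}$ which is the identity on $\overline{K(t)}$, preserves $\Omega$, and sends $u$ to $u+1$. The extensions of $\Omega(t)$ defined by $tu$ and $t(u+1)$ are distinct, so $\Omega(s)\cap\iota(\Omega(s))=\Omega(t)$. If $\delta$ were algebraic over $K(t)$, it would be fixed by $\iota$, hence defined over $\Omega(t)$. Its trace under $\Gamma$ is zero, so we would have $p\delta=0$, a contradiction.

\textbf{Step 2:} choice of $x$. The point $\sigma$ is defined over $R(s)$ for a finite extension $R$ of $K(u)$. Let $T$ be the smooth projective model of $R$ over $K$; it need not be geometrically connected. Fix a closed point $Q$ which is a pole of $u$. By weak approximation, there is an $x\in R$ which is regular and \'etale at $Q$, whose value at $Q$ generates the residue field over $K$, and which has a pole at every other pole of $u$. Then $R/K(x)$ is separable, say of degree $m$. Moreover, some geometric fiber of $x$ contains exactly one pole of $u$, and $x$ is unramified at that pole.

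Thus $K(x)^\sep$ has a valuation, trivial on $\overline{K}$, at which exactly one of the $m$ images of $u$ has a pole. After conjugating the valuation, this can be any prescribed one. So no nontrivial $\FF_p$-linear combination of these images lies in $\overline{K}$, and Proposition \ref{prop-line} applies with $N=R$ and $\rho=0$.

\textbf{Step 3:} construction of points. We use the notation of \S\ref{def-Z} with $2n$ in place of $n$. The element $z_i$ of the \'etale $E_{2n}$-algebra $N_i\otimes E_{2n}$ satisfies $\wp(z_i)=tu_i$. So $\sigma$ gives a point of $A$ over this algebra. Let $a_i\in A(E_{2n})$ be its trace. Over a separable closure, $a_i=\sum_{j=1}^m\sigma_j(z_{ij})$, where the $\sigma_j$ are the images of $\sigma$ under the embeddings of $R$ and the $z_{ij}$ are the coordinates of $z_i$.

Since $Z_{2n}$ is geometrically connected, replacing $z_{i1}$ by $z_{i1}+1$ gives a conjugate of $a_i$ over $K(t)$. It differs from $a_i$ by an image of $\delta$. By Step 1, $a_i$ is therefore not algebraic over $K(t)$, while it is algebraic over $K(t,x_i)$. So $a_1,\dots,a_{2n}$ are independent generic points of one-dimensional subvarieties of $A_{\overline{K(t)}}$. On a simple abelian surface, the sum of two such subvarieties is the whole surface. Hence $(a_1+a_2,\dots,a_{2n-1}+a_{2n})$ is a generic point of $A^n$ with values in $E_{2n}$.
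\end{proof}

\subsection{}\label{family-5} Now let $p=5$ and $K=\FF_5(b,c)^\perf$, with $b,c$ indeterminates. Consider over $K(t)$ the equation
\begin{equation}\label{quintic}
wv^2+cv+w^5+w^3+bw=t .
\end{equation}
With $y=2wv+c$ it becomes $y^2=\phi(w)$, where $\phi=w^6+w^4+bw^2-tw+c^2$.

\begin{lemma}\label{lem-5}
Equation (\ref{quintic}) defines a curve of genus two with generic moduli. Its Jacobian $A$ satisfies the hypotheses of Proposition \ref{prop-abelian}.
\end{lemma}

\begin{proof}
The Lie algebra of $\mathrm{GL}_2$ moves the binary sextic $\phi$ in the directions $\phi$, $w\phi'$, $\phi'$ and $w^2\phi'-6w\phi$. Modulo $1,w,w^2$ these are
$$w^6+w^4,\qquad w^6+4w^4,\qquad w^5+4w^3,\qquad -2w^5-4bw^3 .$$
They are linearly independent, as $b\neq 2$. So the $\mathrm{GL}_2$-orbits of the sextics $w^6+w^4+(\text{degree}\leq 2)$ fill out a dense set of sextics. This proves the first assertion. In particular $A$ is geometrically simple \cite{Mo}.

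Let $S$ be the smooth affine surface over $\Omega$ defined by
$$s^5-s=u\,(wv^2+cv+w^5+w^3+bw).$$
Its closed fibers over the $s$-line are given by (\ref{quintic}) with $t\in\Omega$. The sextic $\phi$ is never a square: a square root would have no terms in $w^2$ and $w^0$, whereas $c\neq 0$. So these fibers are integral, and $\Pic(S)$ is the Picard group of the generic fiber. The generic fiber is an affine open subset of our curve over $\Omega(s)$. Hence $\Pic(S)\otimes\QQ$ is a $\Gamma$-equivariant quotient of $A(\Omega(s))\otimes\QQ$, and it suffices to show that $\Gamma$ acts nontrivially on it.

The binary cubic $u(wv^2+w^3)$ has distinct roots, so it equals $\xi_1^3+\xi_2^3$ in suitable linear coordinates. Put $s'=s-u^{1/5}w$. The equation of $S$ becomes
$$s'^5-s'=(\xi_1^3+e_1\xi_1)+(\xi_2^3+e_2\xi_2),\qquad e_1,e_2\in\Omega .$$
Let $D_i^\circ$ be the affine curve $s_i^5-s_i=\xi_i^3+e_i\xi_i$, and $D_i$ its completion, of genus $4$. Setting $s'=s_1+s_2$ presents $S$ as the quotient of $D_1^\circ\times D_2^\circ$ by the antidiagonal subgroup $\Gamma'\subseteq\Gamma^2$. So
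$$\Pic(S)\otimes\QQ=(\Pic(D_1^\circ\times D_2^\circ)\otimes\QQ)^{\Gamma'}.$$

Substituting $\xi_i=\eta^2$, we see that $D_i$ is covered by the curve $s^5-s=\eta(\eta^5+e_i\eta)$. Curves $s^p-s=\eta P(\eta)$ with $P$ additive are supersingular over $\overline{\FF}_p$ \cite{GV}, hence over $\Omega$, since the supersingular locus is closed. So $D_1$ and $D_2$ are supersingular, and the divisorial correspondences on $D_1\times D_2$ span $\mathrm{H}^1(D_1)\otimes\mathrm{H}^1(D_2)$. The group of these correspondences is a quotient of $\Pic(D_1^\circ\times D_2^\circ)$.

Let $\psi$ be a nontrivial character of $\Gamma$. It occurs in $\mathrm{H}^1(D_i)$, because this representation is nonzero, has rational character and has no invariants. So $\psi\otimes\psi$ occurs in $\Pic(D_1^\circ\times D_2^\circ)\otimes\overline{\QQ}_\ell$. It is trivial on $\Gamma'$ and nontrivial on $\Gamma^2/\Gamma'=\Gamma$, as required.
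\end{proof}

\section{Unirationality for moduli spaces of low genus}

To apply Corollary \ref{cor-criterion}, we need special morphisms on curves with generic moduli. We first find their totally non-reduced fibers.

\begin{lemma}\label{lem-divisor}
Let $(p,g)$ be as in Theorem A and $d$ as in \S\ref{small-degree}. There are a perfect field $K$, perfectly rational over $\FF_p$, a curve $C/K$ of genus $g$ with generic moduli, and an effective divisor $D$ of degree $d$ on $C$, such that $|D|$ is a pencil without base points and all geometric multiplicities of $D$ are at least $2$.
\end{lemma}

\begin{proof}
In each case we give an affine space of equations over $\FF_p$ whose smooth members dominate $M_g$. We take for $K$ the perfect closure of its function field, and for $C$ the generic member. We use twice that a curve of genus $g\geq 2$ over an algebraically closed field has a point $P$ with $h^0(\omega(-gP))>0$. Indeed, the map from $\mathrm{H}^0(\omega)\otimes\OO$ to the $(g-1)$-jets of $\omega$ has as determinant a section of $\omega^{g(g+1)/2}$, which must vanish somewhere.

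\textbf{Case $(3,2)$.} Take the curves $y^2=\phi(w)$ with $\phi$ a sextic and $\phi(0)=1$. The point $P=(0,1)$ is not a Weierstrass point, so $D=3P$ works.

\textbf{Case $(3,3)$.} Take the plane quartics having contact at least $3$ with a fixed line at a fixed point $P$. By the remark above, every smooth quartic is geometrically of this form. We have $h^0(3P)=2$ and $h^0(2P)=1$, so $D=3P$ works.

\textbf{Case $(2,3)$.} Take the plane quartics through a fixed point $P$. It is not a flex of the generic member, so $h^0(3P)=1$ and $h^0(4P)=2$. Thus $D=4P$ works.

\textbf{Case $(2,4)$.} The general curve is canonically embedded with bidegree $(3,3)$ in $\PP^1\times\PP^1$. It has contact at most $2$ with every ruling, since contact $3$ at a given point imposes three conditions and the point moves in a surface. By the remark above, some divisor of bidegree $(1,1)$ has contact at least $4$ with it at a point $P$. This divisor is not a pair of rulings, since at most one of the two can be tangent at $P$. So we may assume that it is the diagonal and that $P=(0,0)$.

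Accordingly, take the equations $\phi(w,v)$ of bidegree $(3,3)$ with $w^4\mid\phi(w,w)$. On the generic member $h^0(4P)\geq 2$. Also $h^0(3P)=1$, because a line containing $3P$ would be a ruling. So $D=4P$ works.

\textbf{Case $(2,5)$.} The geometric generic curve $B$ is an intersection of three quadrics in $\PP^4$, so no divisor of degree $3$ on it lies on a line. Let $\mathcal{E}$ be the bundle on $B\times B$ whose fiber at $(P,Q)$ is $\mathrm{H}^0(\omega/\omega(-2P-2Q))$. Write $\omega_1,\omega_2$ for the two pullbacks of the canonical class and $\Delta$ for the diagonal. Then $\mathcal{E}$ is an iterated extension of line bundles of classes
$$\omega_1,\qquad 2\omega_1,\qquad\omega_2-2\Delta,\qquad 2\omega_2-2\Delta .$$
From $\omega_i^2=0$, $\omega_1\omega_2=64$, $\omega_i\Delta=8$ and $\Delta^2=-8$ we get $c_1(\mathcal{E})^2=640$ and $c_2(\mathcal{E})=400$. If the evaluation map $\OO^5\rightarrow\mathcal{E}$ were surjective, its kernel would be a line bundle, forcing $c_1(\mathcal{E})^2-c_2(\mathcal{E})=0$. So some divisor $D=2P+2Q$ spans only a plane, where $P=Q$ is allowed.

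At least a pencil of conics in this plane contains $D$. Only finitely many of them are singular, since each line of a singular one is spanned by a subdivisor of $D$ of degree $2$. So $D$ lies on a smooth conic. Up to projective equivalence it is therefore one of two subschemes defined over $\FF_2$, namely $2(0)+2(\infty)$ or $4(0)$ on a fixed conic. For each of these, the triples of quadrics containing it form a linear space, and at least one of the two families dominates $M_5$. On its generic member $h^0(D)=2$, and $|D|$ has no base point because no divisor of degree $3$ lies on a line.
\end{proof}

\begin{theorem}\label{thm-curves}
For $(p,g)$ as in Theorem A and every $n$, the space $M_{g,n}$ is unirational over $\FF_p$.
\end{theorem}

\begin{proof}
Take $C$ and $D$ as in Lemma \ref{lem-divisor}, and let $x\in K(C)$ have polar divisor $D$. Then $x$ has degree $d$ and is ramified at every point above $\infty$. By Corollary \ref{cor-criterion}, it remains to check separability and monodromy.

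Since $C$ has generic moduli, its geometric automorphism group is trivial for $g\geq 3$ and has order two for $g=2$ \cite{Po}. If $x$ were inseparable, it would be a $p$-th power. Then $C$ would be rational for $p=3$ and hyperelliptic for $p=2$, which is not the case. For $p=3$, cyclic monodromy would give an automorphism of order $3$, so the monodromy group is $S_3$. For $p=2$, imprimitive monodromy would give a separable subextension of index $2$, hence an involution. So the monodromy group is primitive and contains $A_4$. Thus $x$ is special.
\end{proof}

\begin{theorem}\label{thm-surfaces}
If $p\leq 5$, then $Y_n$ is unirational over $\FF_p$ for every $n$. If $p\geq 7$ and $n$ is large, then neither $Y_n$ nor $M_{2,n}$ is unirational over $\overline{\FF}_p$.
\end{theorem}

\begin{proof}
There is a dominant morphism $M_{2,2n}\rightarrow Y_n$, which sends a pointed curve to its Jacobian with the points $\omega^{-1}(P_{2i-1}+P_{2i})$. So the case $p=3$ follows from Theorem \ref{thm-curves}. For $p=2$, the curve $z^2+z=tx+b/x+c/(x+1)$ has generic moduli \cite{Ig}, and we apply Proposition \ref{prop-line} with $K=\FF_2(b,c)^\perf$, $N=R=F$ and $u=x$. For $p=5$, take $A$ as in Lemma \ref{lem-5}. The generic point of $A^n$ lies over that of $Y_n$, so Proposition \ref{prop-abelian} and (\ref{perf-rational}) apply.

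For $p\geq 7$, the three parts of Theorem \ref{thm-known} together show that $Y_n$ is not unirational over $\overline{\FF}_p$ for large $n$. Then neither is $M_{2,n'}$ for $n'\geq 2n$, as it dominates $Y_n$.
\end{proof}

\begin{corollary}\label{cor-congruences}
\leavevmode
\begin{enumerate}
\item For $(p,g)$ as in Theorem A, every $n$ and every power $q$ of $p$, we have $\#\overline{M}_{g,n}(\FF_q)\equiv 1\pmod q$.
\item For $p\leq 5$ and every eigenform $f$, the eigenvalue $a_f(p)$ is divisible by $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm-curves} and Theorem \ref{thm-known} (1), the eigenvalues of the $q$-Frobenius on $\mathrm{H}^i(\overline{M}_{g,n})$ are divisible by $q$ for $i>0$. The trace formula gives (1). Statement (2) follows from Theorem \ref{thm-surfaces} and Theorem \ref{thm-known} (1), (2).
\end{proof}

\end{document}
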